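\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.7cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pro}{\mathbb{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\un}{\mathbf{1}}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\dense}{\mathrm{Dense}}
\newcommand{\froz}{\omega^{froz}}
\newcommand{\eps}{\varepsilon}

\title{Exceptional times for Voronoi percolation with moving points}
\author{Claude}
\date{Autonomous unpublished manuscript}

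\begin{document}
\maketitle

\begin{abstract}
In this paper, the points of a critical planar Voronoi percolation move independently and keep their colors. We prove that exceptional times with an unbounded black component exist as soon as the motion is not deterministic. This covers Brownian motion and every L\'evy process other than a pure drift, and settles a conjecture of Vanneuville, who treated L\'evy processes of sufficiently long range.

For L\'evy processes, we also find the sharp time scale of noise sensitivity, and we express the Hausdorff dimension of the set of exceptional times in terms of the percolation function. The main tool is an inequality showing that random displacements of size $h$ decorrelate crossing events at least as much as resampling a proportion of order $h$ of the colors.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Models and main results}

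In this paper, we study critical planar \textbf{Voronoi percolation} when the centers of the cells move. Let $\omega$ be a Poisson process on $\X=\R^2\times\{-1,1\}$ with intensity $\lambda=\mathrm{Leb}\otimes\frac12(\delta_1+\delta_{-1})$. The points with mark $1$ are black and the others are white; we write $\omega^+$ and $\omega^-$ for their positions. Each closed Voronoi cell takes the color of its center, so the black region is
\[
\cB=\cB(\omega)=\{w\in\R^2 : d(w,\omega^+)\le d(w,\omega^-)\}.
\]
When points are black with probability $p$ instead of $1/2$, we write $\Pro_p$ for the law of the model and $\theta^{an}(p)$ for the probability that $0$ lies in an unbounded black component. This vanishes if and only if $p\le 1/2$ \cite{Zva,BR}. We set
\[
\vartheta(s)=\theta^{an}\big(\tfrac12+\min(s,\tfrac14)\big),\qquad s\ge0 .
\]

We consider two dynamics. In the \textbf{frozen dynamics} $(\froz(t))_{t\ge0}$, the points stay still and each color is resampled at rate $1$. In the second one, the colors are fixed and the points move. We call \textbf{motion} any c\`adl\`ag planar process $X$ that starts from $0$, is continuous in probability, and satisfies
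\begin{equation}\label{e.finite}
\E\Big[\mathrm{Leb}\Big(\bigcup_{t\le T}\big(X_t+[-1,1]^2\big)\Big)\Big]<\infty\quad\text{for all }T<\infty .
\end{equation}
Condition \eqref{e.finite} says that only finitely many points visit a bounded set in a bounded time. L\'evy processes are motions. So are fractional Brownian motion and $X_t=tV$ with $V$ integrable. We displace each point of $\omega$ by its own independent copy of $X$, and we write $\omega(t)$ for the configuration at time $t$. It has the law of $\omega$. Let $\cT$ be the set of \textbf{exceptional times}, that is, of times $t\ge0$ at which $\cB(\omega(t))$ has an unbounded component.

Vanneuville \cite[Theorem 1.2]{V3} proved that $\cT\ne\emptyset$ a.s.\ for L\'evy processes such that $\Pro[|X_t|\ge L]\ge ctL^{-\alpha}$ for all $L\ge1$ and $t\le1$, provided that $\alpha$ is small enough. He conjectured the same for every non-zero L\'evy process, and in particular for Brownian motion. A pure drift has to be excluded, since it only translates the configuration. Our first result shows that this is the only kind of obstruction, even outside the L\'evy class.

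\begin{thm}\label{t.main}
Let $X$ be a motion. If $X$ is not deterministic, then a.s.\ there exist exceptional times. If $X$ is deterministic, then a.s.\ there are none.
\end{thm}

Continuity in probability cannot be dropped: a process that only jumps at time $1$ produces no exceptional time. For L\'evy processes we can say much more. The relevant quantity is
\[
\varphi(t)=\E\big[\min(1,|X_t|)\big].
\]

\begin{thm}\label{t.dim}
Let $X$ be a L\'evy process that is not deterministic. Then, a.s.,
\[
\dim_H\cT=1-\limsup_{t\downarrow0}\frac{\log\vartheta(\varphi(t))}{\log t}>0 .
\]
\end{thm}

Theorem \ref{t.dim} does not assume that any critical exponent exists. If $\vartheta(s)=s^{\beta+o(1)}$, it gives the dimension $1-\beta/\max(1,\alpha)$ for the isotropic $\alpha$-stable process. With the predicted value $\beta=5/36$, this is $31/36$ for $\alpha\le1$ and $67/72$ for Brownian motion. The first number is the dimension for dynamical percolation on the triangular lattice \cite{GPS}. The second was conjectured for the dynamical Bargmann--Fock field in \cite{GV2}.

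\subsection{Previous results on planar Voronoi percolation}

Tassion \cite{Tas} proved the box-crossing property, and Ahlberg, Griffiths, Morris and Tassion \cite{AGMT} proved its quenched version. Vanneuville then obtained quasi-multiplicativity, scaling relations and quenched arm estimates \cite{V1,V2}. In \cite{V3}, he adapted the spectral method of Garban, Pete and Schramm \cite{GPS} and proved sharp estimates for the frozen dynamics, which are an essential input here. His result on moving points follows the work \cite{GV1} on long range exclusion processes. It needs long jumps because the points have to leave the region where the spectral sample is concentrated. Moving points were considered earlier for the Boolean model, away from criticality, in \cite{BMW}.

The recent preprints \cite{O1,O2,O3} establish Cardy's formula for Voronoi percolation and derive several consequences, including the four-arm exponent $5/4$. We do not use them. We expect that they also yield $\beta=5/36$, as in \cite{SW}, but we do not prove this.

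\subsection{Noise sensitivity for moving points}

Let $g_n$ be the indicator that a black path in $[0,n]^2$ joins the two vertical sides. Let $\alpha_j(r,R)$ be the probability that $j$ paths of alternating colors cross the annulus $[-R,R]^2\setminus(-r,r)^2$ (one black path if $j=1$), and let $\alpha_j(R)=\alpha_j(1,R)$.

The sequence $(g_n)$ is noise sensitive, in the sense of \cite{BKS}, when a small proportion of the points are recolored \cite{AGMT} or relocated uniformly in the square \cite{AB}. The sharp time scale is $1/(n^2\alpha_4(n))$ for the frozen dynamics \cite[Theorem 1.7]{V3} and for the birth and death dynamics \cite{BPY}. To our knowledge, noise sensitivity was open for Brownian displacements, even at a fixed time.

\begin{thm}\label{t.NS}
Let $X$ be a L\'evy process that is not deterministic, and let $t_n\in[0,1]$.
\begin{itemize}
\item[i)] If $\varphi(t_n)\,n^2\alpha_4(n)\to\infty$, then $\Cov\big(g_n(\omega(0)),g_n(\omega(t_n))\big)\to0$.
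\item[ii)] If $\varphi(t_n)\,n^2\alpha_4(n)\to0$, then $\Pro\big[g_n(\omega(0))\ne g_n(\omega(t_n))\big]\to0$.
\end{itemize}
\end{thm}

It was conjectured in \cite{V3} that the time scale is $1/(n^2\alpha_4(n))$ for all L\'evy processes. Theorem \ref{t.NS} confirms this for non-deterministic processes of bounded variation, for which $\varphi(t)\asymp t$. It disproves it for Brownian motion, for which $\varphi(t)\asymp\sqrt t$ and the time scale is $1/(n^2\alpha_4(n))^2$.

\subsection{Some notations}

We write $B(z,r)=z+[-r,r]^2$ and $B_r=B(0,r)$. For $R\ge2$, let $f_R$ be the indicator that a black path joins $B_1$ to $\partial B_R$. Let $\cF$ be the family of all the functions $g_n$ and $f_R$. Each $f\in\cF$ is defined by a path property of $\cB$, and $f[A]$ denotes the indicator of the same property for another set $A\subseteq\R^2$.

A function is \textbf{increasing} if it does not decrease when black points are added or white points are removed. For $x\in\X$, let $D_xf(\omega)=f(\omega+x)-f(\omega)$, where $\omega+x$ is $\omega$ with the point $x$ added. If $f$ is increasing, the sign of $D_xf$ is given by the color of $x$. For $x=(z,\sigma)$ and $h\in\R^2$, let $x+h=(z+h,\sigma)$. We identify a set $A\subseteq\R^2$ with $A\times\{-1,1\}$ when convenient.

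The constants $c,C\in(0,\infty)$ may change from line to line. They may depend on $X$ when a motion is given, but not on $f\in\cF$ unless we say so. Suprema over times or configurations define universally measurable functions, which is all that we need.

\subsection{Estimates for crossing and arm events}\label{ss.arm}

Here are the results on Voronoi percolation that we use. The numbering refers to the arXiv versions.

\paragraph{Critical estimates.} Rectangles of a given shape are crossed with probability bounded away from $0$ and $1$ \cite{Tas}. For $j\in\{1,4\}$ and $1\le r\le\rho\le R$, by \cite[(1.1), Propositions 1.6 and 1.13]{V1},
\begin{equation}\label{e.arm}
\alpha_j(r,R)\asymp\alpha_j(r,\rho)\alpha_j(\rho,R),\qquad \alpha_1(r,R)\ge c(r/R)^C,\qquad \alpha_4(r,R)\ge c(r/R)^{2-c}.
\end{equation}
By \cite[Proposition 4.1]{V1}, summing over the unit squares $S$ of the grid $\Z^2$,
\begin{equation}\label{e.pivsum}
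\sum_S\Pro\big[\,0<\E[g_n\mid\omega\setminus S]<1\,\big]\asymp n^2\alpha_4(n).
\end{equation}

\paragraph{Near-critical estimates.} For $s\in(0,1/4]$, let $L(s)\ge1$ be the correlation length at $p=1/2+s$. By \cite[Proposition 1.10 and Theorem 1.11]{V1},
\begin{equation}\label{e.scaling}
L(s)^2\alpha_4(L(s))\asymp1/s,\qquad \vartheta(s)\asymp\alpha_1(L(s))\asymp\Pro_{1/2+s}\big[B_1\leftrightarrow\partial B_{L(s)}\big].
\end{equation}
Together with \eqref{e.arm}, this gives $cs^{-1/2}\le L(s)\le Cs^{-C}$, and $L(s)\le Ck^CL(ks)$ for $1\le k\le 1/(4s)$. Hence the first inequality below holds. The second one, for some $\eps_0>0$, is \cite[Theorem 1.8]{V2}:
\begin{equation}\label{e.theta}
\vartheta(ks)\le Ck^C\vartheta(s)\quad(k\ge1,\ s>0),\qquad \vartheta(s)\ge cs^{1-\eps_0}\quad(s\le1).
\end{equation}

\paragraph{The frozen dynamics.} For $f\in\cF$, the annealed spectral sample $\mathcal S_f$ of \cite{V3} is a random finite set such that
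\begin{equation}\label{e.spec}
\E\big[f(\froz(0))f(\froz(s))\big]=\E[f]\;\E\big[e^{-s|\mathcal S_f|}\big]
\end{equation}
(see \cite[Lemma 2.3]{V3}). In particular, this correlation is non-increasing in $s$. By \cite[Theorems 1.12 and 2.7]{V3} and \eqref{e.arm},
\begin{equation}\label{e.tail}
\Pro\big[|\mathcal S_{f_R}|\le r^2\alpha_4(r)\big]\le C\,\alpha_1(R)/\alpha_1(r)\qquad(r\ge1),
\end{equation}
the case $r>R$ being trivial. Finally, by \cite[Theorem 1.7]{V3},
\begin{equation}\label{e.frozNS}
s_nn^2\alpha_4(n)\to\infty\quad\Longrightarrow\quad\Cov\big(g_n(\froz(0)),g_n(\froz(s_n))\big)\to0 .
\end{equation}

\subsection{Organization of the paper}

In Section \ref{s.comp}, we state a comparison theorem between the two dynamics. We deduce from it Theorem \ref{t.main}, the lower bound in Theorem \ref{t.dim}, and Theorem \ref{t.NS} i). The comparison theorem is proved in Section \ref{s.proof}, and the upper bound in Theorem \ref{t.dim} in Section \ref{s.upper}. The appendices contain estimates on L\'evy processes, the second moment argument, and the proof of Theorem \ref{t.NS} ii).

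\section{Comparison with the frozen dynamics}\label{s.comp}

\subsection{The comparison theorem}

Let $Z$ be a random vector in $\R^2$, and let $Z'$ be an independent copy. Let $\omega^Z$ be obtained by displacing the points of $\omega$ by independent copies of $Z$, and set
\[
m_H(Z)=\E\big[|Z-Z'|\,\un_{|Z-Z'|\le H}\big].
\]

\begin{thm}\label{t.comp}
For every $H\ge1$ there exists $c_H>0$ such that, for every random vector $Z$ and every $f\in\cF$,
\[
\big|\Cov\big(f(\omega),f(\omega^Z)\big)\big|\le\Cov\big(f(\froz(0)),f(\froz(s))\big),\qquad\text{where } s=c_H\,m_H(Z).
\]
\end{thm}

The inequality cannot hold for all functions, because small displacements hardly change the number of black points in a large box. We prove it by interpolating between the two noises, so that we only have to compare the effect of \emph{adding} a point with the effect of \emph{moving} a point by $h$. To add a black point somewhere, one can create it deep inside a black region, where it changes nothing, and then carry it to its destination by steps $h$. There are about $1/|h|$ steps, but the combinatorics of the tiling changes at only a bounded number of them. This is why $s$ is linear rather than quadratic in the displacement.

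Comparing two kinds of pivotal events along an interpolation is an idea of Aizenman and Grimmett \cite{AG}. Differential inequalities for the noise were developed by Tassion and Vanneuville \cite{TV}, and the chaos expansion was used to compare Voronoi dynamics in \cite{BPY}. The new difficulty is that the comparison must hold for a pair of configurations coupled through moving points, in a model whose local geometry can be arbitrarily degenerate. Proposition \ref{p.box} deals with this, without any separation of arms.

\subsection{Correlations of the one-arm event}

\begin{prop}\label{p.two}
Let $X$ be a motion and let $H\ge1$. There exists $C<\infty$ such that, for all $R\ge2$ and $t,t'\ge0$,
\[
\E\big[f_R(\omega(t))f_R(\omega(t'))\big]\le C\,\frac{\alpha_1(R)^2}{\vartheta\big(m_H(X_{t'}-X_t)\big)} .
\]
\end{prop}

\begin{proof}
The pair $(\omega(t),\omega(t'))$ has the law of $(\omega,\omega^Z)$ with $Z=X_{t'}-X_t$. By Theorem \ref{t.comp}, \eqref{e.theta} and \eqref{e.spec}, it suffices to prove that $\E[e^{-s|\mathcal S_{f_R}|}]\le C\alpha_1(R)/\vartheta(s)$ for $s\in(0,1/4]$. Let $r_j=2^jL(s)$ and $k_j=r_j^2\alpha_4(r_j)$. By \eqref{e.arm} and \eqref{e.scaling}, we have $sk_j\ge c2^{cj}$ and $\alpha_1(r_j)\ge c2^{-Cj}\vartheta(s)$. So \eqref{e.tail} gives
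\[
\E\big[e^{-s|\mathcal S_{f_R}|}\big]\le\Pro\big[|\mathcal S_{f_R}|\le k_0\big]+\sum_{j\ge1}e^{-sk_{j-1}}\,\Pro\big[|\mathcal S_{f_R}|\le k_j\big]\le C\,\frac{\alpha_1(R)}{\vartheta(s)} .\qedhere
\]
\end{proof}

\subsection{Proofs of existence of exceptional times and of noise sensitivity}

We need two lemmas, which are proved in Appendices \ref{a.levy} and \ref{a.second}.

\begin{lem}\label{l.levy}
Let $X$ be a L\'evy process that is not deterministic. There exists $H\ge1$ such that, for all $t\in[0,1]$,
\[
ct\le\varphi(t)\le C\sqrt t,\qquad m_H(X_t)\ge c\varphi(t),\qquad \E\Big[\min\Big(1,\sup_{u\le t}|X_u|\Big)\Big]\le C\varphi(t).
\]
\end{lem}

\begin{lem}\label{l.second}
Let $X$ be a motion, let $v_0,d>0$, and let $\tau:[0,v_0]\to\R_+$ be strictly increasing. If
\[
\sup_{R\ge2}\ \frac1{\alpha_1(R)^2}\int_0^{v_0}\!\!\int_0^{v_0}\E\big[f_R(\omega(\tau(v)))f_R(\omega(\tau(v')))\big]\,\frac{dv\,dv'}{|v-v'|^d}<\infty,
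\]
then a.s.\ $\dim_H\tau^{-1}(\cT)\ge d$.
\end{lem}

\begin{proof}[Proof of Theorem \ref{t.main} using Theorem \ref{t.comp}]
If $X$ is deterministic, every $\omega(t)$ is a translate of $\omega(0)$, so $\cT=\emptyset$ a.s. Otherwise, let $Y=X-X'$, where $X'$ is an independent copy of $X$, and choose $T$ such that $\Pro[Y_T\ne0]>0$. Set
\[
u(t)=\E\big[|Y_t|\,\un_A\big],\qquad A=\Big\{\sup_{t\le T}|Y_t|\le H/2\Big\},
\]
where $H\ge1$ is so large that $v_0:=u(T)>0$. The function $u$ is continuous on $[0,T]$, it vanishes at $0$, and $|u(t')-u(t)|\le m_H(X_{t'}-X_t)$. For $v\in[0,v_0]$, let $\tau(v)$ be the first time at which $u$ equals $v$. Then $\tau$ is strictly increasing and
\[
m_H\big(X_{\tau(v')}-X_{\tau(v)}\big)\ge|v-v'| .
\]
By Proposition \ref{p.two} and \eqref{e.theta}, Lemma \ref{l.second} applies with any $d<\eps_0$. Hence $\cT\ne\emptyset$ a.s.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem \ref{t.dim}]
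Let $b$ be the $\limsup$ in the theorem. By \eqref{e.theta} and Lemma \ref{l.levy}, we have $b\le1-\eps_0$. For every $\eps>0$, we have $\vartheta(\varphi(t))\ge c(\eps)t^{b+\eps}$ on $(0,1]$. By Proposition \ref{p.two}, Lemma \ref{l.levy} and \eqref{e.theta}, Lemma \ref{l.second} applies to the identity map of $[0,1]$ with any $d<1-b$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.NS} i)]
Apply Theorem \ref{t.comp} with $Z=X_{t_n}$. By Lemma \ref{l.levy}, the corresponding time $s_n$ is at least $c\varphi(t_n)$, so \eqref{e.frozNS} applies.
\end{proof}

\section{Proof of the comparison theorem}\label{s.proof}

\subsection{Preliminary results and pivotal boxes}

Fix $f\in\cF$. We begin with three facts about a single configuration.

\begin{defi}
Let $f^+_{z,r}(\omega)$ and $f^-_{z,r}(\omega)$ be the maximum and the minimum of $f$ over the configurations that agree with $\omega$ outside $B(z,r)$. Both are increasing functions. The box $B(z,r)$ is \textbf{pivotal} when $\Pi_{z,r}:=f^+_{z,r}-f^-_{z,r}$ equals $1$.

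We tile $B(z,30r)$ by squares of side $r/10$, and we let $\dense^\pm(z,r)$ be the event that each of them contains a point of $\omega^\pm$.
\end{defi}

For $r\ge1$, the event $\dense^\pm(z,r)$ has probability at least $\max(c,1-Ce^{-cr^2})$. It has two consequences.
\begin{itemize}
\item[(D1)] The nearest points of $\omega$ to any $w\in B(z,29r)$ are within distance $r/7$ of $w$.
\item[(D2)] Modifying $\omega$ in $B(z,r)$ does not affect the colored tiling outside $B(z,2r)$.
\end{itemize}
To see (D2), take $w\notin B(z,2r)$ and let $w_0$ be the point of $B(z,r)$ nearest to $w$. Let $w_1$ be the point of the segment $[w_0,w]$ at distance $r/2$ from $w_0$. Some point of $\omega$ is within $r/7$ of $w_1$. It lies outside $B(z,r)$, and it is closer to $w$ than $w_0$ is.

When $\|z\|_\infty/r$ is large, we can apply (D2) with radius $\|z\|_\infty/5$. Since $f$ only depends on the coloring of a bounded set, and $|D_{(z,\sigma)}f|\le\Pi_{z,1}$, we obtain
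\begin{equation}\label{e.apriori}
\int_{\R^2}\Pro[\Pi_{z,r}=1]\,dz\le C(f)\,r^2\quad(r\ge1),\qquad\int_\X\E|D_xf|\,\lambda(dx)<\infty .
\end{equation}

\begin{lem}\label{l.screen}
Let $z\in\R^2$ and $r\ge1$. There are an increasing event $E^+$ and a decreasing event $E^-$, both determined by $\omega\cap B(z,30r)$ and of probability at least $cr^{-C}$, such that $f=f^\pm_{z,r}$ on $E^\pm$.

Suppose moreover that $f=f_R$ with $R>8r+1$. Then there are deterministic sets $\Gamma^\pm\subseteq B(z,22r)$, each a union of at most five segments, such that
\[
\dense^+(z,r)\cap\{\Gamma^+\subseteq\cB\}\subseteq E^+,\qquad\dense^-(z,r)\cap\{\Gamma^-\cap\cB=\emptyset\}\subseteq E^- .
\]
\end{lem}

\begin{proof}
Let $\rho=2r$ and $S=B(z,\rho)$. We will construct an increasing event $G^+$ and a decreasing event $G^-$, determined by $\cB\cap B(z,11\rho)$ and of probability at least $c\rho^{-C}$, such that
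\[
f[\cB\cup S]=f[\cB]\ \text{ on }G^+,\qquad f[\cB\setminus S]=f[\cB]\ \text{ on }G^- .
\]
By (D1), (D2) and the FKG inequality, the events $E^\pm=G^\pm\cap\dense^\pm(z,r)$ then have the required properties. The probability bounds on $G^\pm$ below all follow from the box-crossing property, FKG and \eqref{e.arm}.

Let $(O,\ell)=([0,n]^2,n)$ if $f=g_n$, and $(O,\ell)=(B_R,R-1)$ if $f=f_R$. A path realizing $f$ can be taken in $O$, and its diameter for the sup norm is at least $\ell$. If $S\cap O=\emptyset$, we take the sure event. If $S$ meets $O$ and $\ell\le4\rho$, then $O\subseteq B(z,11\rho)$, and we take $G^+=\{f=1\}$ and $G^-=\{f=0\}$. Assume now that $S$ meets $O$ and that $\ell>4\rho$.

Let $G^-$ be the event that $B(z,2\rho)\setminus(S\cup\cB)$ contains a circuit around $S$. On this event, a black path that meets $S$ stays in $B(z,2\rho)$, so it is too short to realize $f$.

Suppose that $f=f_R$ and that $B(z,2\rho)$ meets $B_1$. Then $S\subseteq B_{4\rho}$ and $B_{8\rho}\subseteq B(z,11\rho)$. Let $G^+$ be the event that there are a black path from $B_1$ to $\partial B_{8\rho}$ and a black circuit around $B_{4\rho}$ in $B_{8\rho}\setminus B_{4\rho}$. If $R\le8\rho$, then $f=1$ on $G^+$. Otherwise, any path from $B_1$ to $\partial B_R$ meets the circuit after its last visit to $B_{4\rho}$, so $S$ is not needed.

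In all other cases, let $G^+$ be the event that there is a black circuit around $S$ in $B(z,2\rho)\setminus S$. For $f_R$, let $\gamma_0$ be this circuit, and let $T_1=B_1$ and $T_2=\R^2\setminus(-R,R)^2$. For $g_n$, let $T_1,T_2$ be the vertical sides of $O$. Since $n>4\rho$, both $O\cap S$ and $O\setminus B(z,2\rho)$ are connected, so some component $\gamma_0$ of the intersection of the circuit with $O$ separates them in $O$. In both cases, each $T_i$ is connected and is not contained in $B(z,2\rho)$. Consider a path in $\cB\cup S$ that realizes $f$ and visits $S$. The union of $T_1$ and of the part of the path up to its first visit to $S$ is connected, so it meets $\gamma_0$. The same holds for $T_2$ and the part after the last visit. Thus $f[\cB]=1$.

For the last assertion, take $\Gamma^\pm=\partial B(z,2\rho)$, except that $\Gamma^+=\partial B_{8\rho}\cup([1,8\rho]\times\{0\})$ when $B(z,2\rho)$ meets $B_1$.
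\end{proof}

The next lemma turns such events into a bound on pivotal probabilities.

\begin{lem}\label{l.FKG}
Let $\zeta$ be a Poisson process with finite intensity $\pi$, on a space whose elements are black or white. Let $F^-\le F\le F^+$ be increasing $\{0,1\}$-valued functions of $\zeta$. Suppose that $F=F^\pm$ on $E^\pm$, where $E^+$ is increasing, $E^-$ is decreasing, and both have probability at least $p_0>0$. Then
\[
\E[F^+-F^-]\le\frac2{p_0}\int\E|D_xF|\,\pi(dx).
\]
\end{lem}

\begin{proof}
By the FKG inequality \cite[Theorem 20.4]{LP}, we have $\E[F]\ge p_0\E[F^+]$ and $\E[1-F]\ge p_0\E[1-F^-]$. Both right-hand sides are at least $p_0\E[F^+-F^-]$. Hence $\mathrm{Var}(F)\ge\frac{p_0}2\E[F^+-F^-]$. The Poincar\'e inequality \cite[Theorem 18.7]{LP} gives $\mathrm{Var}(F)\le\int\E[(D_xF)^2]\,\pi(dx)$.
\end{proof}

The third fact describes how $f$ depends on the position of one point. Signs take values in $\{-,0,+\}$.

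\begin{lem}\label{l.sign}
Let $z\in\R^2$ and $r\ge1$. There is a deterministic family $\mathcal D$ of at most $C$ polynomials on $(\R^2)^6$, of degree at most $6$, such that the following holds on $\dense^+(z,r)$.
\begin{itemize}
\item[i)] Let $y,y'\in B(z,r)$ satisfy $f(\omega+(y,\sigma))\ne f(\omega+(y',\sigma))$. Then some polynomial of $\mathcal D$, evaluated at some $6$-tuple of points of $(\omega\cap B(z,3r))\cup\{y\}$, changes sign when $y$ is replaced by $y'$.
\item[ii)] Let $N=1+|\omega\cap B(z,3r)|$. Each segment in $B(z,r)$ can be partitioned into at most $CN^6$ intervals on which $y\mapsto f(\omega+(y,\sigma))$ is constant. The partition depends on $\omega$ only through $\omega\cap B(z,3r)$.
\end{itemize}
\end{lem}

\begin{proof}
Write $C(u)$ for the cell of $u$ in $\omega+(y,\sigma)$. Since cells are convex, $f$ is determined by the colors and by the knowledge of which sets $C(u)\cap C(v)\cap P$ are empty. Here $u$ and $v$ may coincide, and $P$ ranges over $O$, its sides, and $B_1$, where $O$ is as in the proof of Lemma \ref{l.screen}.

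By (D2), the part of such a set outside $B(z,2r)$ does not depend on $y$. By (D1), its part inside $B(z,2r)$ is empty unless $u,v\in B(z,3r)$. In that case, this part is the set of $w\in P\cap B(z,2r)$ that satisfy the linear inequalities
\[
2w\cdot(u'-u)\le|u'|^2-|u|^2,\qquad 2w\cdot(u'-v)\le|u'|^2-|v|^2
\]
for all the points $u'$ of $\omega+(y,\sigma)$ in $B(z,3r)$. A bounded polygon is non-empty if and only if it has a vertex. So, by Cramer's rule, its emptiness is decided by the signs of the minors of order $2$ and $3$ of the system, right-hand sides included. Each row is either one of a bounded number of fixed rows, or a polynomial of degree at most $2$ in two points. This proves i).

When $y$ moves along a line, each of these at most $CN^6$ polynomials vanishes either identically or at no more than $6$ points. This proves ii).
\end{proof}

\subsection{A product structure for the noise}

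Fix $H\ge1$. We call a Markov kernel $M$ on $\X$ \textbf{admissible} if the measure $m(dx,dy)=\lambda(dx)M(x,dy)$ is symmetric and is carried by pairs whose positions are at distance at most $H$. We study the noise that moves each point according to the kernel $\frac34\Id+\frac14M$. This noise does not act independently on disjoint regions. To recover independence, we enlarge the probability space.

Let $\xi$ be a Poisson process on $\X^2$ with intensity $m$, whose elements we call \textbf{dominoes}. Their first coordinates form a Poisson process $\omega=\omega(\xi)$ with intensity $\lambda$. Let $\xi'$ be obtained by reversing each domino independently with probability $1/4$. Then $\omega(\xi')$ is obtained from $\omega(\xi)$ by the noise above. For $g\in L^2$, set
\[
Q(g)=\E[g(\xi)g(\xi')].
\]
For a box $\Lambda$, let $\xi_\Lambda$ be the set of dominoes whose midpoint lies in $\Lambda$. Let $\E_\Lambda$ be the conditional expectation given $\xi_{\Lambda^c}$. For a possible value $\zeta$ of $\xi_\Lambda$, let $g_\zeta(\xi)=g(\zeta+\xi_{\Lambda^c})$.

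\begin{lem}\label{l.Q}
The function $Q^{1/2}$ is a seminorm, and $0\le g\le g'$ implies $Q(g)\le Q(g')$. Moreover,
\begin{equation}\label{e.Q}
Q(\E_\Lambda g)\le Q(g),\qquad\int2^{-|\zeta|}Q(g_\zeta)\,\Pro[\xi_\Lambda\in d\zeta]\le Q(g)\le\int Q(g_\zeta)\,\Pro[\xi_\Lambda\in d\zeta].
\end{equation}
\end{lem}

\begin{proof}
Monotonicity is clear. Write $Q(g)=\langle g,Tg\rangle$. The operator $T$ is the tensor product $T_\Lambda\otimes T_{\Lambda^c}$ of the operators that act on $\xi_\Lambda$ and on $\xi_{\Lambda^c}$. Since $m$ is symmetric, the orientations are independent fair bits once the unoriented dominoes are given. On one bit, the noise is self-adjoint with eigenvalues $1$ and $1/2$. Hence $T_\Lambda$ and $T_{\Lambda^c}$ are self-adjoint and non-negative, and $2^{-|\xi_\Lambda|}\le T_\Lambda\le\Id$ as operators. As $T_\Lambda$ fixes the constants, it also dominates the projection onto the constants. Tensoring these three inequalities with $T_{\Lambda^c}\ge0$ gives \eqref{e.Q}.
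\end{proof}

The two quantities that we have to control are
\[
I=\int_\X Q(D_xf)\,\lambda(dx),\qquad q(r)=\int_{\R^2}Q(\Pi_{z,r})\,dz .
\]
They are finite by \eqref{e.apriori}. Note that $Q(D_xf)=Q(|D_xf|)$, because $D_xf$ has constant sign.

\subsection{From pivotal boxes to pivotal points}

\begin{prop}\label{p.box}
There is an absolute constant $C$ such that $q(r)\le Cr^CI$ for all $H\ge1$, all admissible $M$, all $f\in\cF$ and all $r\ge H$.
\end{prop}

\begin{proof}
Fix $z$, and let $\Lambda=B(z,31r)$ and $V_z=\E_\Lambda\Pi_{z,r}$. Since $r\ge H$, the process $\omega(\xi_\Lambda)$ contains $\omega\cap B(z,30r)$ and is contained in $B(z,32r)$. It is a Poisson process with intensity at most $\lambda$, independent of $\xi_{\Lambda^c}$. We condition on $\xi_{\Lambda^c}$ and apply Lemma \ref{l.FKG} to this process, with the events of Lemma \ref{l.screen}. This gives
\[
V_z\le Cr^C\int_{B(z,32r)}\E_\Lambda|D_xf|\,\lambda(dx).
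\]
By Lemma \ref{l.Q}, the triangle inequality for $Q^{1/2}$ and the Cauchy--Schwarz inequality, we get $Q(V_z)\le Cr^C\int_{B(z,32r)}Q(D_xf)\,\lambda(dx)$. Hence, for an absolute constant $C_1\ge2$,
\begin{equation}\label{e.V}
\int Q(V_z)\,dz\le C_1r^{C_1}I .
\end{equation}

We now use a device from the proof of quasi-multiplicativity for coupled configurations in \cite[Section 5]{GPS}. Conditioning on $(\xi_{\Lambda^c},\xi'_{\Lambda^c})$ shows that
\[
Q(\Pi_{z,r})\le\E\big[\min(V_z(\xi),V_z(\xi'))\big].
\]
For $v,v'\ge0$ and $\eps>0$, we have $\min(v,v')\le\eps\un_{v>0}\un_{v'>0}+vv'/\eps$. Moreover, $V_z>0$ implies $\Pi_{z,32r}=1$, because $\Pi_{z,32r}$ dominates $\Pi_{z,r}$ and does not depend on $\xi_\Lambda$. Integrating over $z$ and using \eqref{e.V}, we obtain
\[
q(r)\le\eps\,q(32r)+\eps^{-1}C_1r^{C_1}I .
\]
We choose $\eps=32^{-C_1-1}$ and iterate. For every $k\ge1$,
\[
q(r)\le\eps^kq(32^kr)+\eps^{-1}C_1r^{C_1}I\sum_{j<k}32^{-j}.
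\]
The first term tends to $0$ as $k\to\infty$ by \eqref{e.apriori}.
\end{proof}

\subsection{Moving a point versus adding a point}

\begin{prop}\label{p.move}
For every $H\ge1$ there exists $c_1=c_1(H)>0$ such that, for all admissible $M$, all $f\in\cF$ and all $|h|\le H$,
\[
\int_\X Q(D_xf-D_{x+h}f)\,\lambda(dx)\ge c_1|h|\,I .
\]
\end{prop}

\begin{proof}
Say that $(y,\sigma)\in\X$ is \textbf{buried} if $B(y,10)$ contains no point of color $-\sigma$, while each of the $400$ unit squares that tile it contains a point of color $\sigma$. This has a fixed positive probability. Adding a buried point does not change $\cB$. Indeed, any $w$ with $|w-y|\le3$ is strictly closer to the color $\sigma$ than to the color $-\sigma$, both before and after. If $|w-y|>3$, then an existing point of color $\sigma$ is closer to $w$ than $y$ is.

Let $h\ne0$, and let $r\ge H$ be chosen later. Fix $x=(z,\sigma)$ and let $\Lambda=B(z,31r)$. Let $\mathcal G$ be the event that:
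\begin{itemize}
\item[(a)] $\dense^+(z,r)$ holds;
\item[(b)] $|\xi_\Lambda|\le2(64r)^2$;
\item[(c)] $x+kh$ is buried for some integer $0\le k\le r/|h|$.
\end{itemize}
This event is determined by $\xi_\Lambda$. The variable $|\xi_\Lambda|$ is Poisson with mean at most $(64r)^2$. Among the points in (c), at least $r/(30+H)$ are at mutual distances at least $30$, and these are buried independently. Hence $\Pro[\mathcal G^c]\le Ce^{-cr/H}$, uniformly in $x$, $h$ and $M$.

Write $\nabla_x=D_xf-D_{x+h}f$. Let $\zeta$ be a value of $\xi_\Lambda$ in $\mathcal G$, and let $k$ be as in (c). Since $(D_{x+kh}f)_\zeta=0$,
\[
(D_xf)_\zeta=\sum_{0\le j<k}(\nabla_{x+jh})_\zeta .
\]
By Lemma \ref{l.sign} ii), together with (a) and (b), all but $Cr^{12}$ of the terms vanish identically as functions of $\xi_{\Lambda^c}$. \emph{This number does not depend on $h$.} By the triangle and Cauchy--Schwarz inequalities,
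\[
Q\big((D_xf)_\zeta\big)\le Cr^{12}\sum_{0\le j<r/|h|}Q\big((\nabla_{x+jh})_\zeta\big).
\]
For $\zeta\notin\mathcal G$, we simply use $|(D_xf)_\zeta|\le\Pi_{z,32r}$. We integrate over $\zeta$, using the upper bound of \eqref{e.Q} for $D_xf$ and, thanks to (b), the lower bound for $\nabla_{x+jh}$:
\[
Q(D_xf)\le C(r)\sum_{0\le j<r/|h|}Q(\nabla_{x+jh})+Ce^{-cr/H}Q(\Pi_{z,32r}).
\]
Here $C(r)$ depends only on $r$. We now integrate over $x$. By translation invariance of $\lambda$ and Proposition \ref{p.box},
\[
I\le C(r)\,\frac{2r}{|h|}\int Q(\nabla_x)\,\lambda(dx)+Cr^Ce^{-cr/H}I .
\]
Choose $r=r(H)$ such that the last term is at most $I/2$. Since $I<\infty$, the result follows.
\end{proof}

\subsection{Interpolation between the two noises}

Let $K$ be a Markov kernel on $\X$ that preserves $\lambda$. Let $\omega^K$ be obtained by moving the points of $\omega$ independently according to $K$, and set $\langle g,g'\rangle_K=\E[g(\omega)g'(\omega^K)]$. For bounded $g$, let $u_k^g(x_1,\dots,x_k)=\E[D_{x_1}\cdots D_{x_k}g]$. Then
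\begin{equation}\label{e.fock}
\langle g,g'\rangle_K=\sum_{k\ge0}\frac1{k!}\big\langle u_k^g,K^{\otimes k}u_k^{g'}\big\rangle_{L^2(\lambda^k)} .
\end{equation}
For $K=\Id$, this is the Fock space representation \cite[Theorem 18.6]{LP}. In general, it shows that both sides are continuous on $L^2$. So it suffices to check \eqref{e.fock} on the total family of products $g=\prod_{x\in\omega}(1+v(x))$ and $g'=\prod_{x\in\omega}(1+v'(x))$, where $v,v'$ take values in $[-1,0]$ and have bounded support. For these, both sides equal $\exp\int(v+v'+v\,Kv')\,d\lambda$.

Now let $K_a=(1-a)K_0+aK_1$, $a\in[0,1]$, where $K_0$ and $K_1$ are two such kernels. We have $u^f_{k+1}(x,\cdot)=u_k^{D_xf}$, and so $\sum_k\frac k{k!}\|u^f_k\|^2=\int\E[(D_xf)^2]\,\lambda(dx)<\infty$. We may therefore differentiate \eqref{e.fock} term by term, which gives
\begin{equation}\label{e.russo}
\frac d{da}\langle f,f\rangle_{K_a}=\int\lambda(dx)\int(K_1-K_0)(x,dy)\,\langle D_xf,D_yf\rangle_{K_a}.
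\end{equation}

\begin{proof}[Proof of Theorem \ref{t.comp}]
Let $Y=Z-Z'$, and let $\nu$ be the law of $Y\un_{|Y|\le H}$. It is symmetric, and $\int|h|\,\nu(dh)=m_H(Z)$. Assume without loss of generality that $c_1\le1/H$, and set $s_0=c_1m_H(Z)/4\le1$.

Let $M_0$ be the kernel that displaces a point by a vector of law $\nu$. Let $M_1$ be the kernel that flips its color with probability $s_0$. Set $M_a=(1-a)M_0+aM_1$ and $K_a=\frac34\Id+\frac14M_a$. All the kernels $M_a$ are admissible.

\paragraph{Step 1. Symmetrization.} In Fourier space, displacement by $Z$ is multiplication by $\chi(w)=\E[e^{iw\cdot Z}]$, and $K_0$ is multiplication by $(3+\widehat\nu(w))/4$. We have
\[
|\chi(w)|\le\frac{1+|\chi(w)|^2}2=\frac{1+\E[\cos(w\cdot Y)]}2\le\frac{1+\widehat\nu(w)}2\le\frac{3+\widehat\nu(w)}4 .
\]
Applying Plancherel's formula to each term $k\ge1$ of \eqref{e.fock}, we obtain
\[
\big|\Cov\big(f(\omega),f(\omega^Z)\big)\big|\le\langle f,f\rangle_{K_0}-\E[f]^2 .
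\]

\paragraph{Step 2. Monotonicity in $a$.} Let $Q$ and $I$ be associated with $M_a$, so that $Q(g)=\langle g,g\rangle_{K_a}$ for functions of $\omega$. Let $\bar x$ denote $x$ with its color flipped. The measures $\lambda(dx)M_i(x,dy)$ both have marginals $\lambda$. So, by polarization, \eqref{e.russo} becomes
\[
8\,\frac d{da}\langle f,f\rangle_{K_a}=\int\nu(dh)\int Q(D_xf-D_{x+h}f)\,\lambda(dx)-s_0\int Q(D_xf-D_{\bar x}f)\,\lambda(dx).
\]
The first term is at least $c_1m_H(Z)I$ by Proposition \ref{p.move}. The last integral is at most $4I$ by the triangle inequality. Hence the derivative is non-negative, and $\langle f,f\rangle_{K_0}\le\langle f,f\rangle_{K_1}$.

\paragraph{Step 3. Conclusion.} The kernel $K_1$ flips each color with probability $s_0/4$. This is the frozen dynamics at the time $s$ defined by $e^{-s}=1-s_0/2$, and $s\ge s_0/2$. Since frozen correlations are non-increasing in time, the theorem holds with $c_H=c_1/8$.
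\end{proof}

\section{Proof of the upper bound on the dimension}\label{s.upper}

In this section, $X$ is a L\'evy process that is not deterministic. For dynamical Bernoulli percolation, the union of the configurations seen during a short time is a slightly supercritical configuration, and this bounds the dimension \cite{SS}. No such inclusion is available for moving points, so we prove a substitute by a second interpolation. The idea of compensating rare degeneracies of the tiling by an increase of $p$ appears in \cite{BR}; see also \cite{BS}. Here we need the sharp exponent for this increase.

\begin{prop}\label{p.hit}
For every $\eps>0$ and all sufficiently small $\delta>0$,
\[
\Pro\big[\exists t\in[0,\delta]:\ f_R(\omega(t))=1\text{ for all }R\big]\le\delta^{-\eps}\,\vartheta(\varphi(\delta)).
\]
\end{prop}

\begin{proof}[Proof of the upper bound in Theorem \ref{t.dim} using Proposition \ref{p.hit}]
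Let $b$ be the $\limsup$ in the theorem. Choose $\delta_k\to0$ such that $\vartheta(\varphi(\delta_k))\le\delta_k^{b-\eps}$. Consider the set of $t\in[0,1]$ at which an unbounded black component meets $B_1$. By stationarity, it is covered by intervals of length $\delta_k$ whose expected number is at most $2\delta_k^{-1+b-2\eps}$. By Fatou's lemma, its dimension is a.s.\ at most $1-b+2\eps$. We conclude by taking a countable union over translations in space and time, and letting $\eps\to0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p.hit}]
We may assume that $\eps<1/4$. Set
\[
\varphi=\varphi(\delta),\qquad s=\delta^{-\eps}\varphi,\qquad R=L(s),\qquad r=(\log(1/\delta))^{2/3}.
\]
By Lemma \ref{l.levy} and Subsection \ref{ss.arm}, we have $s\to0$ and $\delta^{-c}\le R\le\delta^{-C}$ for small $\delta$. Note that $e^{Cr}=\delta^{-o(1)}$, whereas $e^{-cr^2}$ is smaller than every power of $\delta$.

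A \textbf{particle} is a triple $(z,\gamma,\sigma)$, where $\gamma$ is a c\`adl\`ag path on $[0,\delta]$ with $\gamma_0=0$. Its color is $\sigma$ and its position at time $t$ is $z+\gamma_t$. It is \textbf{calm} if $\|\gamma\|:=\sup_t|\gamma_t|\le1$. For a family $\zeta$ of particles, let $\zeta_t$ be the configuration at time $t$, and let
\[
F(\zeta)=\sup_{t\le\delta}f_R(\zeta_t).
\]
This is an increasing function. Given two finite measures $\kappa=(\kappa_+,\kappa_-)$ on paths, let $U(\kappa)=\E[F(\zeta)]$, where $\zeta$ is Poisson with intensity $dz\,\kappa_\sigma(d\gamma)$. We have to bound $U(\mu/2,\mu/2)$, where $\mu$ is the law of $X$ on $[0,\delta]$.

Along the interpolations $a\mapsto\kappa^a$ below, we will use Russo's formula
\begin{equation}\label{e.russo2}
\frac d{da}U(\kappa^a)=\sum_\sigma\int dz\int\dot\kappa^a_\sigma(d\gamma)\,\E\big[D_{(z,\gamma,\sigma)}F\big].
\end{equation}
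It is standard for finite intensities \cite[Chapter 19]{LP}. Our case follows by restricting to the particles that visit $B_\rho$ and letting $\rho\to\infty$. Indeed, these have total intensity $O(\rho^2)$. Moreover, the calm particles have intensity bounded below, so the other particles affect $F$ with probability $O(e^{-c\rho^2})$, uniformly in $a$.

\paragraph{Step 1. Reduction to calm particles.} For a path $\gamma$, let $\tau_0=0$ and $\tau_{i+1}=\inf\{t>\tau_i:|\gamma_t-\gamma_{\tau_i}|>1\}$. Let $N$ be the number of $i\ge0$ such that $\tau_i\le\delta$. For $i<N$, let $\gamma^i_t=\gamma_t-\gamma_{\tau_i}$ if $t\in[\tau_i,\tau_{i+1})$, and $\gamma^i_t=0$ otherwise. These paths are calm. Define
\[
\kappa_+=\frac12\int\sum_{i<N}\delta_{\gamma^i}\,\mu(d\gamma),\qquad\kappa_-=\frac12\,\mu(\,\cdot\,\cap\{N=1\}).
\]
By Lemma \ref{l.levy} and the strong Markov property, $\mu(N>k)\le(C\varphi)^k$. Together with the same lemma, this shows that the total masses $|\kappa_\pm|$ and the mean displacements satisfy
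\begin{equation}\label{e.kappa}
\Big||\kappa_\pm|-\frac12\Big|\le C\varphi,\qquad\int\|\gamma\|\,\kappa_\pm(d\gamma)\le C\varphi .
\end{equation}
Removing white particles increases $F$. Furthermore, at each time, the particle $(z,\gamma,1)$ has the same position as one of the particles $(z+\gamma_{\tau_i},\gamma^i,1)$. Hence
\[
D_{(z,\gamma,1)}F\le\sum_{i<N}D_{(z+\gamma_{\tau_i},\gamma^i,1)}F .
\]
Applying \eqref{e.russo2} along the segment from $(\mu/2,\kappa_-)$ to $\kappa$, we obtain $U(\mu/2,\mu/2)\le U(\kappa)$.

\paragraph{Step 2. Freezing the particles.} Let $\delta_0$ be the Dirac mass at the zero path. For $a\in[0,1]$, set
\[
\kappa_\sigma^a=e^{\sigma sa}\big((1-a)\kappa_\sigma+a|\kappa_\sigma|\delta_0\big).
\]
At $a=1$, nothing moves. Since $\varphi=o(s)$, the black intensity is then at most $1/2+s$ and the white intensity is at least $1/2-s$. So \eqref{e.scaling} gives $U(\kappa^1)\le C\vartheta(s)$.

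From now on, $\zeta$ has intensity $\pi=dz\,\kappa^a_\sigma(d\gamma)$, and $J=\int\E|D_xF|\,\pi(dx)$. By \eqref{e.russo2},
\begin{equation}\label{e.der}
\frac d{da}U(\kappa^a)\ge sJ-2\sum_\sigma\sum_{z_0\in\Z^2}\Delta(z_0,\sigma),
\end{equation}
where
\[
\Delta(z_0,\sigma)=\int_{B(z_0,1/2)}dz\int\kappa_\sigma(d\gamma)\,\Pro\big[F(\zeta+(z,\gamma,\sigma))\ne F(\zeta+(z,0,\sigma))\big].
\]
Let $\dense^\pm_*(z_0,\rho)$ be the event that, in each square in the definition of $\dense^\pm(z_0,\rho)$, a particle of color $\pm$ starts at distance more than $1$ from the boundary. It implies that $\zeta_t\in\dense^\pm(z_0,\rho)$ for all $t$. For large $\rho$, it fails with probability at most $Ce^{-c\rho^2}$. By (D2) with $\rho=\|z_0\|_\infty/5$, the points $z_0\notin B_{2R}$ contribute at most $Ce^{-cR^2}$ to the sum in \eqref{e.der}.

\paragraph{Step 3. Degeneracies are rare.} Fix $z_0\in B_{2R}$, and let $\mathcal D$ be given by Lemma \ref{l.sign} for $(z_0,r)$. Consider $k\le6$ particles, with starting points $z_1,\dots,z_k$ and paths $\gamma_1,\dots,\gamma_k$. Assigning each of the six arguments of a member of $\mathcal D$ to one of these $k$ points gives a polynomial on $(\R^2)^k$. Call the $k$ particles \textbf{degenerate} if $(z_1,\dots,z_k)$ is within distance $\sum_i\|\gamma_i\|$ of the zero set of such a polynomial that is not identically zero.

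Suppose that $\dense^+_*(z_0,r)$ and the event in the definition of $\Delta(z_0,\sigma)$ both occur. Then $f_R(\zeta_t+(z+\gamma_t,\sigma))\ne f_R(\zeta_t+(z,\sigma))$ for some $t$. Lemma \ref{l.sign} i) provides a polynomial with different signs at the two corresponding tuples. One of these signs differs from its sign at the starting points. By the intermediate value theorem, $(z,\gamma,\sigma)$ forms a degenerate family with at most five particles of $\zeta$ that start in $B(z_0,4r)$.

Let $W$ be the measure, for $dz\,\kappa_\sigma(d\gamma)$, of the set of $(z,\gamma)$ with $z\in B(z_0,1/2)$ that have this last property. By Wongkew's theorem \cite{Won}, the $\rho$-neighborhood of the zero set of a non-zero polynomial of bounded degree on $\R^{2k}$ meets a box of radius $4r\ge\rho$ in volume at most $C\rho r^{2k-1}$. The Mecke formula and \eqref{e.kappa} therefore give $\E[W]\le Cr^{11}\varphi$.

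Let $F^+$ and $F^-$ be the maximum and the minimum of $F$ over all the ways of replacing the particles that start in $B(z_0,4r)$ by finitely many calm particles that start there. The event in the definition of $\Delta(z_0,\sigma)$ forces $F^+\ne F^-$, and the pair $(F^+,F^-)$ is independent of $W$. Hence
\begin{equation}\label{e.Delta}
\Delta(z_0,\sigma)\le Ce^{-cr^2}+Cr^{11}\varphi\;\E[F^+-F^-].
\end{equation}

\paragraph{Step 4. Conclusion.} Let $\Gamma^\pm$ be given by Lemma \ref{l.screen} for $(z_0,5r)$. Let $E^\pm_*$ be the event that:
\begin{itemize}
\item $\dense^\pm_*(z_0,5r)$ holds;
\item a particle of color $\pm$ starts in each unit square of the grid $\Z^2$ that meets $\Gamma^\pm$;
\item no particle of the other color starts within distance $10$ of $\Gamma^\pm$.
\end{itemize}
The event $E^+_*$ is increasing and $E^-_*$ is decreasing. Both have probability at least $e^{-Cr}$, and depend only on the particles that start in $B(z_0,160r)$. On $E^\pm_*$, the configuration $\zeta_t$ belongs to the event $E^\pm$ of Lemma \ref{l.screen} for every $t$. Calm particles that start in $B(z_0,4r)$ stay in $B(z_0,5r)$, so $F=F^\pm$ on $E^\pm_*$. We apply Lemma \ref{l.FKG} conditionally on the particles that start outside $B(z_0,160r)$:
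\[
\E[F^+-F^-]\le2e^{Cr}\int\un_{\{x\text{ starts in }B(z_0,160r)\}}\,\E|D_xF|\,\pi(dx).
\]
We insert this in \eqref{e.Delta} and sum over $z_0$. For small $\delta$, \eqref{e.der} becomes
\[
\frac d{da}U(\kappa^a)\ge\big(s-\delta^{-o(1)}\varphi\big)J-\delta^2\ge-\delta^2 .
\]
Thus $U(\mu/2,\mu/2)\le C\vartheta(s)+\delta^2$. By \eqref{e.theta} and Lemma \ref{l.levy}, this is at most $C\delta^{-C\eps}\vartheta(\varphi)$, with constants independent of $\eps$. Since $\eps$ is arbitrary, the proposition follows.
\end{proof}

\appendix

\section{Simple properties of L\'evy processes}\label{a.levy}

\begin{proof}[Proof of Lemma \ref{l.levy}]
Primes denote independent copies. Let $Y=X-X'$ and $\psi(t)=\E[\min(1,|Y_t|)]$, so that $\psi\le2\varphi$. We have $\E[\cos(w\cdot Y_t)]=e^{-t\Psi(w)}$, where $\Psi\ge0$ is continuous and vanishes at $0$. Since $X$ is not deterministic, $\Psi(w_0)>0$ for some $w_0$. As $1-\cos(w_0\cdot y)\le C\min(1,|y|)$, we get $\psi(t)\ge c_0t$ on $[0,1]$ for some $c_0>0$.

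The usual truncation inequality for characteristic functions gives $\Pro[|Y_t|>H]\le4t\sup_{|w|\le4/H}\Psi(w)$. For large $H$, this is at most $c_0t/2\le\psi(t)/2$. Hence $m_H(X_t)\ge\psi(t)/2$.

Write $X$ as the sum of a drift, a compound Poisson process and a centered L\'evy process $M$ with bounded jumps. By Jensen's inequality and L\'evy's maximal inequality,
\[
\E\Big[\min\Big(1,\sup_{u\le t}|X_u|\Big)\Big]\le Ct+\E\Big[\sup_{u\le t}|M_u-M'_u|\Big]\le Ct+2\,\E|M_t-M_t'| .
\]
Since $\E|M_t-M'_t|^2\le Ct$, this is at most $C\sqrt t$. Also, $|y|\le\min(1,|y|)+|y|^2$, and $M_t-M'_t=Y_t$ with probability at least $1-Ct$. So the right-hand side is at most $2\psi(t)+Ct\le C\psi(t)$. In particular $\varphi\asymp\psi$, and all the claims follow.
\end{proof}

\section{The second moment argument}\label{a.second}

\begin{proof}[Proof of Lemma \ref{l.second}]
We follow the method of \cite[Section 6]{SS}. Let $\mathcal K_R$ be the closure of $\{v:f_R(\omega(\tau(v)))=1\}$, and let $\mathcal K=\bigcap_R\mathcal K_R$. The measure
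\[
\mathfrak m_R(dv)=\alpha_1(R)^{-1}f_R(\omega(\tau(v)))\,dv
\]
is carried by $\mathcal K_R$ and has expected mass $v_0$. Its $d$-energy has bounded expectation, so its mass has bounded second moment. By the Paley--Zygmund and Markov inequalities, there is $C$ such that, with probability bounded below in $R$, the mass is at least $v_0/2$ and the energy is at most $C$. With positive probability, this happens for infinitely many integers $R$. A subsequential weak limit is then a non-zero measure of finite $d$-energy on $\mathcal K$. Hence $\dim_H\mathcal K\ge d$ with positive probability.

Let $v\in\mathcal K$ be such that $\tau$ is continuous at $v$ and no point jumps at time $t=\tau(v)$. This excludes only countably many $v$. By \eqref{e.finite}, the functions $d(\cdot,\omega^\pm(t'))$ converge locally uniformly to $d(\cdot,\omega^\pm(t))$ as $t'\to t$. So every limit of points that are black at times $t'\to t$ is black at time $t$. A Hausdorff limit of black paths from $B_1$ to $\partial B_R$ is therefore a connected black set at time $t$. As $\cB\cap B_R$ is a finite union of compact convex sets, $f_R(\omega(t))=1$. This holds for all $R$, and only finitely many cells meet $B_1$, so $t\in\cT$.

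Thus, up to a countable set, $\tau^{-1}(\cT)$ is the union of the analogues of $\mathcal K$ for the boxes $B(z,1)$, $z\in\Z^2$. Its dimension is measurable and invariant under spatial translations. By ergodicity of the marked Poisson process, this dimension is a.s.\ constant, hence a.s.\ at least $d$.
\end{proof}

\section{Stability below the critical time scale}

\begin{proof}[Proof of Theorem \ref{t.NS} ii)]
Let $f=g_n$. We use Proposition \ref{p.box} with $M=\Id$ and $H=1$, in which case $Q(g)=\E[g^2]$ and $I=\int\E|D_xf|\,\lambda(dx)$. Let $S$ be a unit square. On the event that $\E[f\mid\omega\setminus S]\in\{0,1\}$, the Mecke formula shows that a.s.\ $D_xf=0$ for a.e.\ $x\in S$. So \eqref{e.pivsum} gives $I\le Cn^2\alpha_4(n)$. We claim that, for all $h\in\R^2$,
\begin{equation}\label{e.stab}
\int\E|D_xf-D_{x+h}f|\,\lambda(dx)\le C\min(1,|h|)\,I .
\end{equation}
This is clear if $|h|\ge1$, so let $|h|<1$. For $z\in\R^2$, let $k_z$ be the first $k\ge1$ such that $\dense^+(z,2^k)$ holds, and let $N_k=1+|\omega\cap B(z,3\cdot2^k)|$. On $\{k_z=k\}$, we apply Lemma \ref{l.sign} ii) on each line parallel to $h$ and obtain
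\[
\int_{B(z,1/2)}|D_xf-D_{x+h}f|\,\lambda(dx)\le C|h|\,N_k^6\;\Pi_{z,30\cdot2^k}.
\]
The last factor is independent of $N_k^6\un_{k_z=k}$, whose expectation is at most $Ce^{-c4^k}$. Integrating over $z$, we bound the left-hand side of \eqref{e.stab} by $C|h|\sum_ke^{-c4^k}q(30\cdot2^k)$. Proposition \ref{p.box} now gives \eqref{e.stab}.

Finally, apply \eqref{e.russo} with $K_0=\Id$ and with $K_1$ the displacement by $X_t$. Since $|D_xf|\le1$ and $\omega^{K_a}$ has the law of $\omega$, the derivative is at most $C\varphi(t)I$ in absolute value, by \eqref{e.stab}. Therefore
\[
\Pro\big[g_n(\omega(0))\ne g_n(\omega(t))\big]=2\big(\langle f,f\rangle_{K_0}-\langle f,f\rangle_{K_1}\big)\le C\varphi(t)\,n^2\alpha_4(n).\qedhere
\]
\end{proof}

\end{document}
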